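\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\dev}{\mathrm{dev}}
\DeclareMathOperator{\rank}{rank}

\title{Approximating the Distance to Low Rank under Hadamard Functions\\ in Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Streaming algorithms for independence compare a matrix with one prescribed matrix of rank one, the product of its marginals. We show that a streamed matrix can be compared with the \emph{best} matrix of rank $r$, although that matrix is far too large to store. Let $A$ be an $n\times n$ matrix given by $m$ insertions and deletions. Let $g$ be an even function with $g(0)=0$ whose square root is subadditive and increases weakly with $|x|$. We give a one-pass $(1\pm\epsilon)$-approximation of $\inf_{\rank B\le r}\sum_{i,j}g(A_{ij}-B_{ij})$ that keeps $\poly(r,1/\epsilon,\log(nm))$ bits. This covers every even monotone subadditive function, the Huber and Tukey losses, and the entrywise $L_p$ error for all $0\le p\le2$. The case $p=0$ is matrix rigidity, and $p>2$ requires polynomial space. To our knowledge, such an approximation in $o(n)$ space was known only for $p=2$, even when $r=1$. One linear sketch serves all $g$ at once, and the result holds for tensors of any fixed order. As an application, we obtain a $(1\pm\epsilon)$-approximation, in polylogarithmic space, of the statistical distance from a stream of tuples to the nearest product distribution.
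\end{abstract}

\section{Introduction}

A basic question about a table of counts is how well a simple model explains it. Two random variables are independent when their joint distribution is a matrix of rank one. If a hidden variable with $r$ values accounts for their dependence, the matrix has rank at most $r$. We would like to measure the fit of such models when the table arrives as a stream and cannot be stored.

Indyk and McGregor~\cite{IM08} introduced the streaming problem of approximating the $L_1$ distance between a joint distribution and the product of its marginals, and Braverman and Ostrovsky~\cite{BO10} gave the first $(1\pm\epsilon)$-approximation. Braverman, Roytman and Vorsanger~\cite{BRV} placed it in a general setting. They apply a subadditive function $g$ to each entry of an implicitly given matrix, call this a \emph{Hadamard function}, and approximate the sum of the resulting entries with the help of two blackbox algorithms. In this line of work the model is prescribed. Its factors are linear functions of the stream, so it can be subtracted from the data inside a sketch.

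In this paper the implicit matrix is the difference between the data and the \emph{optimal} model of rank $r$. The optimal model depends nonlinearly on the whole stream, and its factors take $\Omega(n)$ bits to write down. We show that its error can nevertheless be approximated in polylogarithmic space, without blackbox assumptions, for a class of functions that contains all the monotone functions of~\cite{BRV}.

\subsection*{Motivating Problem}

In distribution testing, the distance from independence is the distance to the set of all product distributions~\cite{Batu}. Its streaming version is as follows.

\begin{problem}\label{prob:ind}
A stream of tuples from $[n]^k$ has empirical distribution $P$. Approximate
\[
\Delta(P)=\min\Big\{\tfrac12\|P-Q\|_1:\ Q=Q_1\otimes\cdots\otimes Q_k\text{ is a product distribution}\Big\}.
\]
\end{problem}

By the triangle inequality, taking $Q$ to be the product of the marginals overestimates $\Delta(P)$ by a factor of at most $k+1$. This loss is almost attained. Let $P$ have mass $1-\theta$ at $(1,\dots,1)$ and mass $\theta$ at $(2,\dots,2)$. Then $\Delta(P)\le\theta$, while the statistical distance to the product of the marginals is $k\theta-O(\theta^2)$. Thus even an exact solution of the problem of~\cite{IM08,BO10,BRV} does not give a $(1\pm\epsilon)$-approximation for Problem~\ref{prob:ind}.

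Apart from normalization, Problem~\ref{prob:ind} asks for the error of the best rank-one approximation in the entrywise $L_1$ norm. For general rank, this is the objective of robust low-rank approximation. For the squared error, the optimal value can be read from a small sketch~\cite{AN13,LLW24}, which lets one decide whether a factorization is worth computing. Those results rest on Euclidean dimension reduction, which is not available for $L_1$.

\subsection*{Contributions and Techniques}

We make two contributions.

\begin{enumerate}
\item We give a linear sketch of size $\poly(r,1/\epsilon,\log n)$ from which the distance of a matrix to rank $r$ can be approximated to within $1\pm\epsilon$. It works simultaneously for all even monotone functions $g$ with $g(0)=0$ and $\sqrt g$ subadditive. The same holds for tensors of any fixed order (Theorem~\ref{thm:main}). Among the functions $|x|^p$, this is exactly the range in which polylogarithmic space is possible (Corollary~\ref{cor:p}). See Table~\ref{tab}.

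\item For every fixed $k$, we solve Problem~\ref{prob:ind} to within $1\pm\epsilon$ in one pass and $\poly(1/\epsilon,\log(nm))$ bits, with deletions allowed (Corollary~\ref{cor:ind}).
\end{enumerate}

\begin{table}[H]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
Work & Function $g$ & Model $B$ & Factor & Memory (words)\\ \hline
\cite{AN13,LLW24} & $x^2$ & rank $r$ & $1\pm\epsilon$ & $O(r^2/\epsilon^4)$\\ \hline
\cite{SWZ17} & $|x|$ & rank $r$ & $\poly(r,\log n)$ & $\widetilde O(rn)+\poly(r)$\\ \hline
\cite{Ban} & $|x|^p$, $0<p<2$ & rank $r$ & $1+\epsilon$ & offline\\ \hline
\cite{CW22} & $|x|^p$, $1\le p\le2$ & all rows equal & $1+\epsilon$ & $\poly(1/\epsilon,\log n)$\\ \hline
This paper & monotone, $\sqrt g$ subadditive & rank $r$ & $1\pm\epsilon$ & $\poly(r,1/\epsilon,\log n)$\\ \hline
\end{tabular}
\caption{Approximating $\inf_B\sum_{i,j}g(A_{ij}-B_{ij})$. The algorithms of~\cite{SWZ17,Ban} also output factors.}
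\label{tab}
\end{table}

The main danger is that a small sketch admits a good low-rank fit while the matrix does not. A union bound over subspaces cannot exclude this, since a subspace has about $nr$ parameters. Our proof has three steps.

First, we show that subspaces behave like a much smaller family. Given $N$ vectors in $\R^d$, the set of those that are close to a subspace of dimension $r$ is, up to a margin of $\epsilon$, one of only $\exp(\poly(r,1/\epsilon,\log(Nd)))$ sets (Theorem~\ref{thm:cover}). We describe such a set by $r$ of the vectors and a few sampled coordinates of their residuals.

Second, we estimate the sum of the distances from the rows of $A$ to a subspace, using random partial sums of the rows. By the first step, the estimate is correct for all subspaces at once (Theorem~\ref{thm:rows}).

Third, we compress the columns. The row estimator is not a sum, so minimizing it is not a low-rank approximation problem. It is, however, a minimum of maxima, and we turn each maximum into a sum over columns by convex duality. To make this valid for nonconvex $g$, we allow the entries of the factors to be random. This does not change the true optimum, and the first two steps are proved in this generality. The argument can then be repeated for each mode of a tensor.

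Our polynomials have large degree, which grows exponentially with the order of the tensor. Space means the memory kept between updates, and the final decoding is not fast. For matrices and rational powers $|x|^p$, and for Problem~\ref{prob:ind} with $k=2$, decoding also runs in polylogarithmic working space (Lemma~\ref{lem:decode}). In the other cases we claim no bound on the cost of decoding.

\subsection{Related Work}

Li, Woodruff and Yasuda~\cite{LWY21} improved the bounds of~\cite{BO10} for $k$-tuples and treated other distance measures, again for the product of the marginals. Like them and like~\cite{BO10}, we sketch one mode at a time. Sketches that serve many functions $g$ at once are known for plain frequency vectors~\cite{BOR15}.

Andoni and Nguyen~\cite{AN13} estimated the rank-$r$ error in the Frobenius norm from a bilinear sketch, and Li, Lin and Woodruff~\cite{LLW24} found the optimal size of such a sketch. Entrywise $L_1$ approximation is NP-hard already for rank one~\cite{GV}. Song, Woodruff and Zhong~\cite{SWZ17} gave the first approximation algorithms, including streaming ones, and Ban et al.~\cite{Ban} gave offline approximation schemes. Streaming algorithms~\cite{LSW18} and coresets~\cite{LMW26} are also known for the different objective in which each row is measured in the Euclidean norm.

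The closest result to ours is due to Charikar and Waingarten~\cite{CW22}. They sketch the $L_p^p$ median cost for $1\le p\le2$ and use it to estimate clustering costs in insertion-only streams. The median cost is the error of a rank-one model whose left factor is fixed in advance, so it splits into a sum over the columns. In our problem both factors are unknown.

Several of our tools are borrowed. Bases of maximum volume are classical, and were used for entrywise approximation in~\cite{CGK,SWZ19}. Describing an unknown factor by a small sample follows Maurey's empirical method and the guess-a-sketch technique of~\cite{RSW16,Ban}. Our row estimator adapts geometric subsampling~\cite{IW05} and precision sampling~\cite{AKO11}.

\section{Problem Definition and Notation}

The input is a tensor $A$ indexed by $[n]^k$, where the order $k\ge2$ is fixed. It starts at zero, and each of $m$ updates adds $1$ or $-1$ to an entry. We write $\|g[A]\|_1$ for the sum of $g$ over the entries of $A$. A tensor has rank at most $r$ if it is a sum of $r$ outer products of $k$ real vectors.

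\begin{definition}[Loss]
For $\kappa\ge1$, a {\bf $\kappa$-loss} is a function $g:\R\to[0,\infty)$ such that:
\begin{enumerate}
\item $g(0)=0$, and $g$ is nonincreasing on $(-\infty,0]$ and nondecreasing on $[0,\infty)$;
\item $\sqrt{g(x+y)}\le\sqrt{g(x)}+\sqrt{g(y)}$ and $g(-x)\le\kappa g(x)$ for all $x,y$.
\end{enumerate}
An {\bf even loss} is a $1$-loss.
\end{definition}

An even function satisfying the first condition is a loss if it is subadditive, or if $g(x)/x^2$ is nonincreasing for $x>0$. Examples are $|x|^p$ for $0\le p\le2$ (with $|0|^0=0$), $\min(|x|,1)$, $\log(1+|x|)$, and the Huber and Tukey functions. Nonnegative multiples of losses are losses.

\begin{problem}\label{prob:main}
Given a stream defining $A$, an even loss $g$ and a rank $r\ge1$, approximate
\[
\OPT_{g,r}(A)=\inf_{\rank B\le r}\|g[A-B]\|_1 .
\]
\end{problem}

\begin{theorem}\label{thm:main}
Fix $k$. For all $n,r$ and $\epsilon,\delta\in(0,1)$ there are random matrices $S_1,\dots,S_k$, with $n$ columns, $\poly(r,1/\epsilon,\log(n/\delta))$ rows and entries in $\{0,\pm1\}$, and a decoder with the following property. For every real tensor $A$, with probability at least $1-\delta$, for all even losses $g$ simultaneously, the decoder given $g$ and $(S_1\otimes\cdots\otimes S_k)A$ returns a $(1\pm\epsilon)$-approximation of $\OPT_{g,r}(A)$. The sketch and its randomness can be maintained in one pass with $\poly(r,1/\epsilon,\log(nm/\delta))$ bits.
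\end{theorem}

For Problem~\ref{prob:ind} we need a variant with two asymmetric losses.

\begin{theorem}\label{thm:two}
Theorem~\ref{thm:main} also holds for the quantity
\[
\inf_{\rank B\le r}\max\big\{\|g_1[A-B]\|_1,\ \|g_2[A-B]\|_1\big\},
\]
where $g_1,g_2$ are convex subadditive $\kappa$-losses. The bounds are then also polynomial in $\kappa$.
\end{theorem}

We prove the two theorems together. In the \emph{even case}, all losses are even, and \emph{signs} $\sigma_1,\sigma_2,\dots$ are $4$-wise independent and uniform in $\{\pm1\}$. In the \emph{subadditive case}, all losses are subadditive $\kappa$-losses, and all signs equal $1$. From now on $\epsilon\le1/100$ is the reciprocal of an integer.

\begin{definition}[Cost]\label{def:cost}
Fix a partition of the coordinates of $\R^d$ into $q$ {\bf types}. Choose one $\kappa$-loss for each type, and let $g_j$ be the loss of coordinate $j$. For each $j$, choose a finitely supported distribution $\pi_j$ on $\R^r$. These choices define the {\bf cost}
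\[
c(y)=\inf_{u\in\R^r}\ \sum_{j=1}^d\E_{v\sim\pi_j}\,g_j\big(y_j-\langle u,v\rangle\big),\qquad y\in\R^d .
\]
\end{definition}

If all $\pi_j$ are point masses, $c(y)$ is the distance from $y$ to a subspace of dimension at most $r$. A positive multiple of a cost is a cost.

We use three standard facts. Signs of real numbers lie in $\{-,0,+\}$.

\begin{fact}[\cite{War,PR}]\label{fact:warren}
A list of $a$ real polynomials of degree at most $D$ in $b$ variables takes at most $(2aD)^{O(b)}$ sign vectors.
\end{fact}

\begin{fact}[{\cite[Chapter 3]{OM}}]\label{fact:minors}
For a real matrix $W$, the set of sign vectors of the vectors $Wx$ is determined by the signs of the square minors of $W$.
\end{fact}

\begin{fact}[{\cite[Section 3]{BBL}}]\label{fact:sample}
Consider a class of functions $X$ from a finite probability space to $[-J,J]$ that has at most $\mathcal N$ distinct restrictions to any $t$ points. For independent samples $w_1,\dots,w_t$,
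\[
\E\sup_X\Big|\frac1t\sum_iX(w_i)-\E X\Big|\le2J\sqrt{2\ln(2\mathcal N)/t}.
\]
\end{fact}

\section{Approximating Subadditive Costs}

Costs inherit the properties of losses. The next lemma is proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lem:basic}
Every cost $c$ satisfies $c(0)=0$ and $\big|\sqrt{c(y+z)}-\sqrt{c(y)}\big|\le\sqrt{\kappa c(z)}$. In both the even and the subadditive case, $c(\sigma_iy)=c(y)$, and all fixed vectors $y_i$ satisfy
\[
\E\Big[c\Big(\sum_i\sigma_iy_i\Big)^2\Big]\le576\Big(\sum_ic(y_i)\Big)^2 .
\]
\end{lemma}

We now show that costs have few distinct behaviors on any finite set of vectors.

\begin{theorem}\label{thm:cover}
For any $y_1,\dots,y_N\in\R^d$ there is a family $\mathcal H$ of subsets of $[N]$ with
\[
\ln|\mathcal H|\le\poly\big(q,r,\kappa,1/\epsilon,\log(2Nd)\big)
\]
such that for every cost $c$, some $H\in\mathcal H$ satisfies
\[
\{a:c(y_a)<1\}\subseteq H\subseteq\{a:c(y_a)\le1+7\epsilon\}.
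\]
\end{theorem}

\begin{proof}
Put $K=\kappa r^2$, $J=\lceil900K^3/\epsilon^3\rceil$ and $T=\epsilon J/K$, so that $\sqrt T\ge30K/\epsilon$. We construct a set $H$ for each cost, and then count the sets that arise. Fix $c$ and let $I=\{a:c(y_a)<1\}$. If $I$ is empty, take $H=\emptyset$.

\medskip\noindent\emph{Step 1: a basis of input vectors.}
An \emph{atom} is a pair $w=(j,v)$ with $v$ in the support of $\pi_j$. Its mass is $\mu(w)=\pi_j(v)$. For a real function $z$ on atoms, let $G(z)=\sum_w\mu(w)g_j(z(w))$. By Minkowski's inequality, $\sqrt G$ is subadditive. We regard $y\in\R^d$ as the function $y(j,v)=y(j)$. Then $G(y)=\sum_jg_j(y(j))$ does not involve the distributions $\pi_j$.

For $a\in I$, choose $u_a$ so that the residual $e_a(j,v)=y_a(j)-\langle u_a,v\rangle$ has $G(e_a)<1$. Among the vectors $u_a$, take a basis of their span that has maximum volume. By Cramer's rule, we obtain $a_1,\dots,a_r\in I$, possibly with repetitions, such that each $u_a$ with $a\in I$ equals $\sum_h\alpha_hu_{a_h}$ for some $\alpha\in[-1,1]^r$. For all $a\in[N]$ and $\alpha\in[-1,1]^r$, define
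\[
f_{a,\alpha}=y_a-\sum_h\alpha_hy_{a_h}\in\R^d,\qquad z_\alpha=\sum_h\alpha_he_{a_h}.
\]
The sum $f_{a,\alpha}+z_\alpha$ is the residual of $y_a$ for $u=\sum_h\alpha_hu_{a_h}$. Therefore
\begin{equation}\label{eq:res}
G(f_{a,\alpha}+z_\alpha)\ge c(y_a)\ \text{ always, and for $a\in I$ some $\alpha$ has } f_{a,\alpha}+z_\alpha=e_a .
\end{equation}

By the definition of a loss, $g_j(\pm z_\alpha(w))\le\kappa r\sum_hg_j(e_{a_h}(w))$. The right side has $\mu$-integral less than $K$. Adding a positive constant to it, we get a function $\nu>0$ on atoms with
\begin{equation}\label{eq:env}
g_j(\pm z_\alpha(w))\le\nu(w)\ \text{ for all }\alpha,w,\qquad \sum_w\mu(w)\nu(w)=K .
\end{equation}
In particular, for $a\in I$ the vector $\alpha$ of~\eqref{eq:res} satisfies
\begin{equation}\label{eq:4K}
G(f_{a,\alpha})=G(e_a-z_\alpha)\le(1+\sqrt K)^2\le4K .
\end{equation}

\noindent\emph{Step 2: sampling the correction.}
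Write $f=f_{a,\alpha}$ and $z=z_\alpha$. Draw an atom $w$ with probability $\mu(w)\nu(w)/K$, and define
\[
\phi_w(x)=\min\Big\{\Big\lfloor\frac{Kg_j(x)}{\epsilon\nu(w)}\Big\rfloor,J\Big\},\qquad
X_{a,\alpha}(w)=\phi_w\big(f(w)+z(w)\big)-\phi_w\big(f(w)\big).
\]
We claim that if $G(f)\le5K$, then
\begin{equation}\label{eq:bias}
\big|\epsilon\,\E X_{a,\alpha}-\big(G(f+z)-G(f)\big)\big|\le2\epsilon .
\end{equation}
Indeed, $(\epsilon\nu/K)\phi_w(x)$ is obtained by capping $g_j(x)$ at $T\nu$ and rounding down to a multiple of $\epsilon\nu/K$. By~\eqref{eq:env}, the rounding contributes at most $\epsilon$ to the left side of~\eqref{eq:bias}.

For the cap, consider one atom and abbreviate $\zeta=g_j(f(w))$ and $\zeta'=g_j(f(w)+z(w))$. By~\eqref{eq:env}, $|\sqrt{\zeta'}-\sqrt\zeta|\le\sqrt\nu$. The cap has an effect only if $\max(\zeta,\zeta')>T\nu$. In that case $\sqrt\zeta\ge(\sqrt T-1)\sqrt\nu$, so $\nu\le4\zeta/T$. The capped difference lies between $0$ and $\zeta'-\zeta$, so the error is at most
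\[
|\zeta'-\zeta|\le2\sqrt{\zeta\nu}+\nu\le6\zeta/\sqrt T .
\]
The total error from the cap is thus at most $6G(f)/\sqrt T\le\epsilon$. This proves~\eqref{eq:bias}.

Each $\phi_w$ takes at most $J+1$ values, and its sublevel sets are intervals. For fixed $a$, the values of $X_{a,\alpha}$ on $t$ given atoms are therefore determined by the signs of $O(tJ)$ affine functions of $\alpha$. By Fact~\ref{fact:warren}, the class of all $X_{a,\alpha}$ has at most $N(2tJ)^{O(r)}$ restrictions to these atoms. By Fact~\ref{fact:sample}, for a fixed $t=\poly(J,r,\log(2N))$ there are atoms $w_i=(j_i,v_i)$, $i\in[t]$, whose average $\bar X_{a,\alpha}=\frac1t\sum_iX_{a,\alpha}(w_i)$ is within $1$ of $\E X_{a,\alpha}$ for all $a,\alpha$. Hence, whenever $G(f)\le5K$,
\begin{equation}\label{eq:samp}
\big|\epsilon\bar X_{a,\alpha}-\big(G(f+z)-G(f)\big)\big|\le3\epsilon .
\end{equation}

\noindent\emph{Step 3: the set $H$.}
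Let $\Gamma$ consist of $0$ and the numbers $\frac{\epsilon}{2d}(1+\frac{\epsilon}{8K})^i$ for $i=0,1,\dots$, up to the first one that exceeds $4K$. Let $\psi_j(x)$ be the largest element of $\Gamma$ that is at most $g_j(x)$, and let $\widetilde G(f)=\sum_j\psi_j(f(j))$. Then $\widetilde G(f)\le G(f)$. If $\widetilde G(f)\le4K$, no term is the largest element of $\Gamma$, and so
\[
G(f)\le\Big(1+\frac{\epsilon}{8K}\Big)\widetilde G(f)+\frac\epsilon2\le\widetilde G(f)+\epsilon\le5K .
\]
Let $H$ be the set of $a\in[N]$ for which some $\alpha\in[-1,1]^r$ satisfies
\begin{equation}\label{eq:test}
\widetilde G(f_{a,\alpha})\le4K\qquad\text{and}\qquad\widetilde G(f_{a,\alpha})+\epsilon\bar X_{a,\alpha}\le1+3\epsilon .
\end{equation}
If $a\in I$, then~\eqref{eq:res}, \eqref{eq:4K} and~\eqref{eq:samp} show that $a\in H$. If $a\in H$, then~\eqref{eq:res} and~\eqref{eq:samp} give
\[
c(y_a)\le G(f+z)\le G(f)+\epsilon\bar X_{a,\alpha}+3\epsilon\le1+7\epsilon .
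\]

\noindent\emph{Step 4: counting.}
The test~\eqref{eq:test} uses $q$ step functions $\psi_j$, one for each type, and $t$ step functions $\phi_{w_i}$. Each is specified by its sublevel sets, which are intervals containing $0$. So $H$ is determined by the following data.
\begin{itemize}
\item The discrete data are $a_1,\dots,a_r$, $j_1,\dots,j_t$, and whether each endpoint of each interval is open, closed or infinite.
\item The real data $\vartheta$ are the finite endpoints and the $rt$ numbers $e_{a_h}(w_i)$.
\end{itemize}
With $b=O(q|\Gamma|+tJ+tr)$, there are at most $b$ real parameters and at most $N^rd^{\,t}3^{b}$ choices of the discrete data. Fix the discrete data.

Whether $(a,\alpha)$ satisfies $\alpha\in[-1,1]^r$ and~\eqref{eq:test} depends only on the signs of $b'=O(r+d|\Gamma|+tJ)$ functions. These are $\alpha_h\pm1$, and the differences between an endpoint and the corresponding argument $f_{a,\alpha}(j)$ or $f_{a,\alpha}(j_i)+\sum_h\alpha_he_{a_h}(w_i)$. Each is affine in $\alpha$, with coefficients affine in $\vartheta$. Let $W_a(\vartheta)$ be the matrix with $r+1$ columns whose rows are the coefficients of these functions and of the constant function $1$. The sign vectors attained as $\alpha$ varies are those of the vectors $W_a(\vartheta)x$ that are positive in the row of the constant function. By Fact~\ref{fact:minors}, the signs of the minors of $W_a(\vartheta)$ thus determine whether $a\in H$.

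Over all $a$ there are $N(2b')^{O(r)}$ minors, each a polynomial in $\vartheta$ of degree at most $r+1$. By Fact~\ref{fact:warren}, they take $\exp(O(b(r\log b'+\log N)))$ sign vectors. Since $|\Gamma|=O((K/\epsilon)\log(Kd/\epsilon))$, the theorem follows.
\end{proof}

\section{Algorithm for Summing Row Costs}

Let $x_1,\dots,x_n\in\R^d$ be the rows of a matrix, and write $F(c)=\sum_ic(x_i)$. Algorithm~\ref{alg:rows} draws a matrix $S$ whose action on these rows lets us estimate $F(c)$ for every cost $c$. Its parameters are
\[
L=\lceil\log_{1+\epsilon}(8n/\epsilon)\rceil,\qquad
\eta=\frac{\epsilon^5}{576\kappa^2(L+1)},\qquad
\gamma=\frac{\epsilon\eta^2}{2},\qquad
\rho_\ell=\frac{2\gamma}{(1+\epsilon)^{\ell}}\quad(0\le\ell\le L).
\]
Let $n'$ be the least power of two that is at least $1/(\epsilon\rho_L)$. Note that $n'\ge n$.

\begin{algorithm}[H]
\caption{Sum-Row-Costs}\label{alg:rows}
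\begin{enumerate}
\item Perform $s$ independent trials. In each, draw pairwise independent $\xi_1,\dots,\xi_n$, uniform in $\{1/n',2/n',\dots,1\}$. Independently, draw signs $\sigma_1,\dots,\sigma_n$.
\item The matrix $S$ has a row $b$ for each trial and each level $0\le\ell\le L$. This row computes
\[
Y_b=\sum_{i:\ \xi_i\le\rho_\ell}\sigma_ix_i,\qquad\text{and has coefficient }\lambda_b=\gamma/\rho_\ell .
\]
\item Call a set $\Lambda$ of rows \emph{admissible} if it consists of all the rows of some set of at least $(1-\gamma)s$ trials. For a cost $c$, return
\[
\widehat F(c)=\min_{\Lambda\text{ admissible}}\ \max_{b\in\Lambda}\ \lambda_b\,c(Y_b).
\]
\end{enumerate}
\end{algorithm}

A trial is specified by a seed of $O(\log n')$ bits. Within one trial, write $Y_\ell$ for the vector at level $\ell$, and let $Z(c)=\max_\ell c(Y_\ell)/\rho_\ell$. Then $\widehat F(c)$ is $\gamma$ times the $(1-\gamma)$-quantile of $Z(c)$ over the trials. The tail of $Z(c)$ is described by the following lemma, which we prove in Appendix~\ref{app:trial}.

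\begin{lemma}\label{lem:trial}
If $F(c)>0$ and $\gamma/2\le p\le2\gamma$, then
\[
(1-9\epsilon)p\le\Pr[Z(c)>F(c)/p]\le(1+6\epsilon)p .
\]
\end{lemma}

\begin{theorem}\label{thm:rows}
In both the even and the subadditive case, there is $s=\poly(q,r,\kappa,1/\epsilon,\log(nd/\delta))$ such that for any fixed $x_1,\dots,x_n$, with probability at least $1-\delta$, every cost $c$ satisfies
\[
(1-27\epsilon)F(c)\le\widehat F(c)\le(1+27\epsilon)F(c).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:cover} to the vectors $Y_\ell$ given by \emph{all} seeds and all levels, obtaining a family $\mathcal H$. The logarithm of the number of these vectors is $O(\log n'+\log L)$. Each tuple $(H_0,\dots,H_L)\in\mathcal H^{L+1}$ defines an event $E$ about one trial, namely that $Y_\ell\notin H_\ell$ for some $\ell$. Given a cost $c$ and $\tau>0$, choose $H_\ell$ for the cost $c/(\tau\rho_\ell)$. The resulting event satisfies
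\begin{equation}\label{eq:sandwich}
\{Z(c)>(1+7\epsilon)\tau\}\subseteq E\subseteq\{Z(c)\ge\tau\}.
\end{equation}
Take $s\ge(\epsilon\gamma)^{-2}\big((L+1)\ln|\mathcal H|+\ln(2/\delta)\big)$. By Hoeffding's inequality, with probability at least $1-\delta$, the frequency of each such event among the trials is within $\epsilon\gamma$ of its probability. Assume that this holds.

If $F(c)=0$, then Lemma~\ref{lem:basic} gives $c(Y_b)=0$ for every $b$, and $\widehat F(c)=0$. Otherwise we may scale $c$ so that $F(c)=1$.

For the upper bound, use~\eqref{eq:sandwich} with $\tau=(1+\epsilon)(1+8\epsilon)/\gamma$. Lemma~\ref{lem:trial} with $p=\gamma/(1+8\epsilon)$ gives $\Pr[E]\le(1+6\epsilon)p\le(1-\epsilon)\gamma$. So at most $\gamma s$ trials lie in $E$. The remaining trials give an admissible set, and $\widehat F(c)\le(1+7\epsilon)\gamma\tau\le1+27\epsilon$.

For the lower bound, let $p=(1+20\epsilon)\gamma$ and use~\eqref{eq:sandwich} with $\tau=1/((1+7\epsilon)p)$. Then $\Pr[E]\ge(1-9\epsilon)p\ge(1+2\epsilon)\gamma$. So more than $\gamma s$ trials lie in $E$, and every admissible set includes one of them. Hence $\widehat F(c)\ge\gamma\tau\ge1-27\epsilon$.
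\end{proof}

\subsection{Algorithm for the Distance to Low Rank}

We apply Algorithm~\ref{alg:rows} to each mode in turn, with independent matrices $S_1,\dots,S_k$. Let $D_0$ consist of one element $*$, and let $D_i$ be the product of $D_{i-1}$ with the set of rows of $S_i$. Applying $S_1,\dots,S_i$ to the first $i$ modes of $A$ gives a tensor $M^i$, with entries $M^i(a,j_{i+1},\dots,j_k)$ for $a\in D_i$. Thus $M^0=A$, and the algorithm stores only $M^k$.

For $0\le i<k$, we draw $S_{i+1}$ for the following input. The coordinates are the triples $(a,h,j')\in D_i\times\{1,2\}\times[n]^{k-i-1}$, and the type of a coordinate is $(a,h)$. The vectors are
\[
x_j(a,h,j')=M^i(a,j,j'),\qquad j\in[n].
\]
They do not depend on $S_{i+1}$, and by linearity $Y_b(a,h,j')=M^{i+1}((a,b),j')$. We use failure probability $\delta/k$ at each stage. With probability at least $1-\delta$, the conclusion of Theorem~\ref{thm:rows} then holds at all stages. Assume from now on that it does, and fix any two losses $g_1,g_2$ of the case under consideration.

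\begin{definition}[Random Factor]
A {\bf random factor} $\pi$ is a list $(\pi_j)_{j\in[n]}$ of finitely supported distributions on $\R^r$.
\end{definition}

\begin{definition}[Constraint]
A {\bf constraint} $C$ of stage $i$ is a finite list of terms $(w,h,a,\Phi)$. Here $w\ge0$, $h\in\{1,2\}$, $a\in D_i$, and $\Phi$ is a $(k-i)$-linear form on $\R^r$ (a number, if $i=k$). Its error on random factors $\pi^{i+1},\dots,\pi^k$ is
\[
\err(C;\pi^{i+1},\dots,\pi^k)=\sum_{(w,h,a,\Phi)\in C}w\sum_{j_{i+1},\dots,j_k}\E\,g_h\big(M^i(a,j_{i+1},\dots,j_k)-\Phi(v_{i+1},\dots,v_k)\big),
\]
where the vectors $v_l\sim\pi^l_{j_l}$ are independent. For a finite nonempty list $\K$ of constraints, let
\[
\val_i(\K)=\inf_{\pi^{i+1},\dots,\pi^k}\ \max_{C\in\K}\ \err(C;\pi^{i+1},\dots,\pi^k).
\]
\end{definition}

Let $\Phi_0(v_1,\dots,v_k)=\sum_{t=1}^r\prod_lv_l(t)$. Let $\K_0$ consist of the two constraints with the single terms $(1,1,*,\Phi_0)$ and $(1,2,*,\Phi_0)$. Drawing all vectors of $k$ random factors independently gives a random tensor $B$ of rank at most $r$, and the two errors are $\E\|g_h[A-B]\|_1$ for $h=1,2$. Point masses give every tensor of rank at most $r$.

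If $g_1=g_2=g$, it follows that $\val_0(\K_0)=\OPT_{g,r}(A)$. If $g_1,g_2$ are convex, replace each distribution by a point mass at its mean. This replaces $B$ by $\E B$, and by Jensen's inequality it increases neither error. So in that case $\val_0(\K_0)$ is the quantity of Theorem~\ref{thm:two}.

The decoder moves from one stage to the next by two operations on constraints. For $\omega\in\R_{\ge0}^{\K}$, let $C_\omega$ be the concatenation of the constraints $C\in\K$, with the weights in $C$ multiplied by $\omega_C$. For a constraint $C$ of stage $i$, a row $b$ of $S_{i+1}$ and $u\in\R^r$, let $C^{b,u}$ be the constraint of stage $i+1$ obtained by replacing each term $(w,h,a,\Phi)$ by $(\lambda_bw,\,h,\,(a,b),\,\Phi(u,\cdot))$.

\begin{algorithm}[H]
\caption{$\Est_i(\K)$}\label{alg:est}
\begin{enumerate}
\item If $i=k$, return $\val_k(\K)$, which depends only on the sketch $M^k$.
\item Let $\Omega$ be the finite set of $\omega\in\R_{\ge0}^{\K}$ whose entries are multiples of $\epsilon/|\K|$ and have sum at most $1+\epsilon$.
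\item A \emph{plan} $\chi$ chooses, for each $\omega\in\Omega$, an admissible set $\Lambda_\omega$ of rows of $S_{i+1}$ and vectors $u_{\omega,b}\in\R^r$ for $b\in\Lambda_\omega$. Let $\K_\chi$ be the list of all constraints $C_\omega^{b,u_{\omega,b}}$.
\item Return $\inf_\chi\Est_{i+1}(\K_\chi)$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:step}
For every $i<k$ and every finite nonempty list $\K$ of constraints of stage $i$,
\[
(1-27\epsilon)\val_i(\K)\le\inf_\chi\val_{i+1}(\K_\chi)\le(1+27\epsilon)(1+\epsilon)\val_i(\K).
\]
\end{lemma}

\begin{proof}
Fix $\pi'=(\pi^{i+2},\dots,\pi^k)$, which is empty if $i=k-1$. For $\omega\in\R_{\ge0}^{\K}$, define
\[
c_\omega(y)=\inf_{u\in\R^r}\sum_{(w,h,a,\Phi)\in C_\omega}w\sum_{j'}\E\,g_h\big(y(a,h,j')-\Phi(u,v_{i+2},\dots,v_k)\big).
\]
This is a cost in the sense of Definition~\ref{def:cost}. The loss of type $(a,h)$ is $g_h$ multiplied by the total weight of the terms with this $a$ and $h$. To sample the vector at coordinate $(a,h,j')$, pick one of these terms with probability proportional to its weight, draw $v_{i+2},\dots,v_k$, and take the coefficients of the linear form $\Phi(\cdot,v_{i+2},\dots,v_k)$. If the total weight is zero, any distribution will do. Since the minimization over $\pi^{i+1}$ splits over $j\in[n]$,
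\begin{equation}\label{eq:split}
\inf_{\pi^{i+1}}\err(C_\omega;\pi^{i+1},\pi')=\sum_jc_\omega(x_j)=F(c_\omega).
\end{equation}

Let $V(\pi')=\inf_{\pi^{i+1}}\max_{C\in\K}\err(C;\pi^{i+1},\pi')$. The errors are affine in $\pi^{i+1}$, so the achievable vectors of errors form a convex subset of $\R^{\K}$. This set is disjoint from the open convex set of vectors all of whose entries are less than $V(\pi')$. A separating functional has nonnegative coefficients, and we normalize it to a probability vector $\omega$. By~\eqref{eq:split}, it has $F(c_\omega)\ge V(\pi')$. Conversely, $F(c_\omega)\le\|\omega\|_1V(\pi')$ for every $\omega$. Rounding a probability vector up gives an element of $\Omega$, and $F(c_\omega)$ is monotone in $\omega$. Hence
\begin{equation}\label{eq:dual}
V(\pi')\le\max_{\omega\in\Omega}F(c_\omega)\le(1+\epsilon)V(\pi').
\end{equation}

By Theorem~\ref{thm:rows}, replacing $F$ by $\widehat F$ changes the middle expression by a factor in $1\pm27\epsilon$. By the definitions, $\lambda_bc_\omega(Y_b)=\inf_u\err(C_\omega^{b,u};\pi')$. Therefore
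\[
\max_{\omega\in\Omega}\widehat F(c_\omega)
=\max_{\omega\in\Omega}\ \min_\Lambda\ \max_{b\in\Lambda}\ \inf_u\ \err(C_\omega^{b,u};\pi')
=\inf_\chi\ \max_{C\in\K_\chi}\err(C;\pi').
\]
Finally, take the infimum over $\pi'$. The set of plans does not depend on $\pi'$, so the two infima commute and the right side becomes $\inf_\chi\val_{i+1}(\K_\chi)$. Since $\inf_{\pi'}V(\pi')=\val_i(\K)$, the lemma follows from~\eqref{eq:dual}.
\end{proof}

\subsection{Space Bounds}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}]
Lemma~\ref{lem:step} holds for all lists of constraints and all pairs of losses. By downward induction on $i$,
\[
(1-27\epsilon)^k\val_0(\K_0)\le\Est_0(\K_0)\le\big((1+27\epsilon)(1+\epsilon)\big)^k\val_0(\K_0).
\]
Dividing $\epsilon$ by $O(k)$ gives the stated accuracy.

The matrix $S_{i+1}$ is drawn for $q=2|D_i|$ types and $d\le2|D_i|n^k$ coordinates. So
\[
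|D_{i+1}|\le\poly\big(|D_i|,r,\kappa,1/\epsilon,\log(n/\delta)\big),
\]
and for fixed $k$ the size $|D_k|$ of the sketch is polynomial in $r,\kappa,1/\epsilon$ and $\log(n/\delta)$. Each trial stores a seed of $O(\log n')$ bits, from which the entries of its rows are computed. An update to entry $(j_1,\dots,j_k)$ adds $\pm S_1e_{j_1}\otimes\cdots\otimes S_ke_{j_k}$ to $M^k$, where $e_j$ is a standard basis vector. The entries of $M^k$ are thus integers of absolute value at most $m$.
\end{proof}

For matrices, the space bound can include the decoder.

\begin{lemma}\label{lem:decode}
Let $k=2$. Suppose the losses are $|x|^p$ for a fixed rational $p\in[0,2]$, or the two losses used in Corollary~\ref{cor:ind}. Then $\Est_0(\K_0)$ can be computed to within $1\pm\epsilon$ in working space $\poly(r,1/\epsilon,\log(nm/\delta))$.
\end{lemma}

\begin{proof}
Unrolling Algorithm~\ref{alg:est} gives
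\[
\Est_0(\K_0)=\inf_\chi\ \max_{\omega\in\Omega}\ \min_\Lambda\ \max_{b\in\Lambda}\ \inf_u\ \err(C_\omega^{b,u}),
\]
where $\chi$ is a plan for $\K_0$, and $\Omega$ and $C_\omega$ are formed from $\K_\chi$. As $|\K_0|=2$, a plan has polynomially many entries, and so does $\omega$. The losses are semialgebraic. So ``$\Est_0(\K_0)<\theta$'' is a sentence over the reals of polynomial size with three blocks of quantifiers. Sentences with a fixed number of blocks are decidable in polynomial space~\cite{Ren}.

It remains to bound the range of a binary search. If $\rank A\le r$, the optimum is zero. Otherwise $A$ has a nonsingular integer submatrix of order $r+1$, whose least singular value is at least $((r+1)m)^{-r}$. Every $B$ of rank at most $r$ then differs from $A$ by $(2rm)^{-O(r)}$ in some entry. So a nonzero optimum lies between $\epsilon(2rm)^{-O(r)}$ and $(nm)^2$.
\end{proof}

\section{Applications}

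\subsection*{The Distance to the Nearest Product Distribution}

\begin{corollary}\label{cor:ind}
For fixed $k$, one pass and $\poly(1/\epsilon,\log(nm/\delta))$ bits suffice to approximate $\Delta(P)$ to within $1\pm\epsilon$ with probability at least $1-\delta$. Deletions are allowed, provided the final counts are nonnegative and not all zero.
\end{corollary}

\begin{proof}
Write $x_+=\max(x,0)$, and let $\Sigma B$ be the sum of the entries of $B$. Define
\[
\dev(B)=\max\big\{\Sigma(P-B)_+,\ \Sigma(B-P)_+\big\}.
\]
We claim that $\Delta(P)$ is the infimum of $\dev(B)$ over all real tensors of rank at most one. For a distribution $Q$ we have $\dev(Q)=\frac12\|P-Q\|_1$, which gives one inequality.

For the other, let $B=v_1\otimes\cdots\otimes v_k$. If $\Sigma B\le0$, then $\dev(B)\ge1\ge\Delta(P)$. Otherwise, by negating pairs of factors, we may assume that every $\Sigma v_i$ is positive. Let $B'=(v_1)_+\otimes\cdots\otimes(v_k)_+$. It agrees with $B$ on its support, so $\Sigma(B'-P)_+\le\Sigma(B-P)_+$. Also $\Sigma B'\ge\Sigma B$, and therefore
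\[
\Sigma(P-B')_+=\Sigma(B'-P)_++1-\Sigma B'\le\Sigma(B-P)_++1-\Sigma B=\Sigma(P-B)_+ .
\]
Thus $\dev(B')\le\dev(B)$. Now $Q=B'/\Sigma B'$ is a product distribution. If $\Sigma B'\ge1$, then $Q\le B'$ and $\frac12\|P-Q\|_1=\Sigma(Q-P)_+\le\dev(B')$. If $\Sigma B'\le1$, then $Q\ge B'$ and $\frac12\|P-Q\|_1=\Sigma(P-Q)_+\le\dev(B')$. This proves the claim.

Let $g_1(x)=x_++\epsilon(-x)_+$ and $g_2(x)=g_1(-x)$. These are convex subadditive $(1/\epsilon)$-losses, and
\[
\dev(B)\le\max_h\|g_h[P-B]\|_1\le(1+\epsilon)\dev(B).
\]
Apply Theorem~\ref{thm:two} with $r=1$ to the tensor of counts, and divide the answer by the total count.
\end{proof}

\subsection*{Entrywise $L_p$ Error and Rigidity}

\begin{corollary}\label{cor:p}
Fix $p\ge0$, let $k=2$ and $n\ge2r$, and consider approximating $\inf_{\rank B\le r}\sum_{i,j}|A_{ij}-B_{ij}|^p$ in one pass. If $p\le2$, then $\poly(r,1/\epsilon,\log(nm))$ bits suffice for a factor $1\pm\epsilon$. If $p>2$, then a factor $2$ requires $\Omega(n^{2-4/p})$ bits, on streams of length $\poly(n)$.
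\end{corollary}

\begin{proof}
The first part is Theorem~\ref{thm:main}. For the second, a constant-factor approximation of the $L_p$ norm of $N$ integers requires $\Omega(N^{1-2/p})$ bits~\cite{BJKS}. Arrange such integers as a matrix $X$ of order $n-r$, and let $\beta=\poly(n)$ bound its entrywise norm $\|X\|_p$. Let $A$ be block diagonal with blocks $tI_r$ and $X$.

The optimum is at most $\|X\|_p^p$. Suppose $\rank B\le r$ and $\|A-B\|_p\le\beta$, and split $B$ into the same blocks. For $t\ge2r\beta$, the block $B_{11}$ has an inverse of operator norm at most $2/t$. Hence $B_{22}=B_{21}B_{11}^{-1}B_{12}$ has entries of absolute value at most $2r\beta^2/t$. For a large enough $t=\poly(n)$ and $X\ne0$, we get $\|A-B\|_p\ge\|X-B_{22}\|_p\ge\frac12\|X\|_p$. So the optimum determines $\|X\|_p$ to within a constant factor.
\end{proof}

For $p=0$, the quantity in Corollary~\ref{cor:p} is the rigidity of $A$ over the reals~\cite{Val}: the least number of entries that must be changed to reduce the rank to $r$. A polynomial dependence on $r$ is unavoidable for every $p$, since deciding whether the optimum is zero already takes $\Omega(r^2)$ bits~\cite{CW09}.

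\subsection*{Other Implicit Matrices and Models}

The sketch of an outer product $x_1\otimes\cdots\otimes x_k$ is computed from the vectors $S_ix_i$. So Theorem~\ref{thm:main} applies to the implicit matrices of~\cite{BRV}, such as a joint distribution minus the product of its marginals.

Moreover, Lemma~\ref{lem:step} holds with any $k$-linear form in place of $\Phi_0$, on the same event. Truncating the sum in $\Phi_0$ gives the distances to all ranks up to $r$ from one sketch. Taking the infimum over all forms gives the distance to tensors of multilinear (Tucker) rank at most $(r,\dots,r)$. The zero form gives $\|g[A]\|_1$, which is the statistic studied in~\cite{BRV,LWY21}.

\appendix

\section{Proof of Lemma~\ref{lem:basic}}\label{app:basic}

\begin{proof}
Use the atoms and the function $G$ from the proof of Theorem~\ref{thm:cover}. The cost $c(y)$ is the infimum of $G$ over the residuals of $y$. Sums and negatives of residuals are residuals of the corresponding sums and negatives. Hence $c(0)=0$, $\sqrt c$ is subadditive, and $c(-z)\le\kappa c(z)$. This gives the first inequality and the identity $c(\sigma_iy)=c(y)$. In the subadditive case $c$ is itself subadditive, which gives the second inequality.

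In the even case, we first treat one even loss $g$ and real numbers $z_i$, not all zero. For $t>0$, monotonicity and the subadditivity of $\sqrt g$ give
\[
g(x)\le\lceil|x|/t\rceil^2g(t)\le(2+2x^2/t^2)\,g(t).
\]
Let $t^2=\sum_iz_i^2$ and $X=\sum_i\sigma_iz_i$. By $4$-wise independence $\E X^4\le3t^4$, so
\[
(\E g(X)^2)^{1/2}\le(2+2\sqrt3)g(t)\le6g(t).
\]
For $z_i\ne0$ we also have $g(t)\le\lceil t/|z_i|\rceil^2g(z_i)\le4(t/z_i)^2g(z_i)$. Multiplying by $z_i^2/t^2$ and summing gives $g(t)\le4\sum_ig(z_i)$. Thus $(\E g(X)^2)^{1/2}\le24\sum_ig(z_i)$, which is trivial if all $z_i$ vanish.

Now let $e_i$ be any residual of $y_i$. Then $\sum_i\sigma_ie_i$ is a residual of $\sum_i\sigma_iy_i$. Applying the scalar bound at each atom and then Minkowski's inequality, we obtain
\[
\Big(\E\, c\Big(\sum_i\sigma_iy_i\Big)^2\Big)^{1/2}\le24\sum_iG(e_i).
\]
Take the infimum over the residuals $e_i$.
\end{proof}

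\section{Proof of Correctness of a Single Trial}\label{app:trial}

\begin{proof}[Proof of Lemma~\ref{lem:trial}]
Write $c_i=c(x_i)$, $F=F(c)$ and $\tau=F/p$. Note that $p\le\epsilon\eta^2$. We have $\Pr[\xi_i\le t]\le t$ for all $t\ge0$, and $\Pr[\xi_i\le\rho_\ell]\ge(1-\epsilon)\rho_\ell$ for all levels $\ell$.

\medskip\noindent\emph{The noise.}
Call $i$ \emph{big} if $\xi_i\le c_i/(\eta\tau)$. By pairwise independence, two indices are big with probability at most $(p/\eta)^2\le\epsilon p$. Let $I_\ell$ be the set of indices that are not big and have $\xi_i\le\rho_\ell$, and let $W_\ell=\sum_{i\in I_\ell}\sigma_ix_i$. Each $i\in I_\ell$ has $c_i<\eta\tau\rho_\ell$. Again by pairwise independence,
\[
\E\Big(\sum_{i\in I_\ell}c_i\Big)^2\le(\rho_\ell F)^2+\eta\tau\rho_\ell\cdot\rho_\ell F=(p^2+\eta p)(\tau\rho_\ell)^2\le2\eta p(\tau\rho_\ell)^2 .
\]
The signs are independent of $I_\ell$. So Lemma~\ref{lem:basic} and Markov's inequality give
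\[
\Pr[\kappa c(W_\ell)>\epsilon^2\tau\rho_\ell]\le\frac{576\kappa^2\cdot2\eta p}{\epsilon^4}=\frac{2\epsilon p}{L+1}.
\]
Call the trial \emph{good} if at most one index is big and $\kappa c(W_\ell)\le\epsilon^2\tau\rho_\ell$ for all $\ell$. It is good except with probability $3\epsilon p$. In a good trial, let $b_\ell=c_i$ if a big index $i$ has $\xi_i\le\rho_\ell$, and $b_\ell=0$ otherwise. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:good}
\big|\sqrt{c(Y_\ell)}-\sqrt{b_\ell}\big|\le\epsilon\sqrt{\tau\rho_\ell}\qquad\text{for all }\ell .
\end{equation}

\noindent\emph{The upper bound.}
If the trial is good and $Z(c)>\tau$, then~\eqref{eq:good} gives $b_\ell>(1-\epsilon)^2\tau\rho_\ell$ for some $\ell$. So some $i$ has $\xi_i<c_i/((1-\epsilon)^2\tau)$. This happens with probability at most $p/(1-\epsilon)^2\le(1+3\epsilon)p$. Adding $3\epsilon p$ proves the upper bound.

\medskip\noindent\emph{The lower bound.}
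Consider the indices with $c_i\ge\epsilon F/n$. Their costs sum to at least $(1-\epsilon)F$. For each of them,
\[
(1+\epsilon)^2\rho_L<\epsilon p/n\le c_i/\tau\le p\le\rho_0 .
\]
Let $\ell(i)$ be the first level with $(1+\epsilon)^2\rho_{\ell(i)}<c_i/\tau$. It exists and is at least $1$, so $\rho_{\ell(i)}\ge c_i/((1+\epsilon)^3\tau)$. Let $E_i$ be the event $\xi_i\le\rho_{\ell(i)}$. If $E_i$ occurs in a good trial, then $i$ is big, and~\eqref{eq:good} gives $c(Y_{\ell(i)})>\tau\rho_{\ell(i)}$. Hence $Z(c)>\tau$.

We have $\Pr[E_i]\le c_i/\tau$. By Bonferroni's inequality and pairwise independence,
\[
\Pr\Big[\bigcup_iE_i\Big]\ge\frac{(1-\epsilon)^2}{(1+\epsilon)^3}\,p-p^2\ge(1-6\epsilon)p .
\]
Subtracting $3\epsilon p$ proves the lower bound.
\end{proof}

\end{document}
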